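# Negative amphichiral knots need not be concordant to strongly negative amphichiral knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$ we construct a negative amphichiral knot that is slice in the boundary sum of $n$ copies of Kawauchi's rational homology ball, but is not topologically slice in any rational homology ball $Z$ with $\dim H_1(Z;\mathbb F_2)<n$. For $n\ge2$ these knots are not concordant to strongly negative amphichiral knots. This answers two questions of Di Prisa, Lee and Şavk. The same construction gives rationally slice knots that generate a subgroup $\mathbb Z^\infty$ of the topological concordance group.

## 1. Introduction

A knot $K\subset S^3$ is *negative amphichiral* if an orientation-reversing diffeomorphism of $S^3$ carries $K$ to its reverse. It is *strongly* negative amphichiral if the diffeomorphism can be chosen to be an involution. Negative amphichiral knots are the only known source of torsion in the concordance group. Gordon asked whether they represent every class of order two [Kir, Problem 1.94].

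### Previous results

Hyperbolic negative amphichiral knots are strongly negative amphichiral [K79], but Hartley [H] showed that this fails for general knots. Kawauchi [K09] proved that every strongly negative amphichiral knot is smoothly slice in a rational homology ball. Levine [Lev] proved that a single ball $V$, with $H_1(V)=\mathbb Z/2$ and $V\cong -V$, serves for all of them.

Di Prisa, Lee and Şavk [DLS] proved that every negative amphichiral knot $K$ is slice in $\natural^nV$ for some $n$. They denote the least such $n$ by $\operatorname{Kaw}(K)$. They also showed that $K$ is strongly negative amphichiral if it is fibered, and is concordant to such a knot under a condition on its JSJ decomposition. They asked (Questions 1 and 3 of the arXiv version):

* Is there a negative amphichiral knot with $\operatorname{Kaw}(K)>1$?
* Is every negative amphichiral knot concordant to a strongly negative amphichiral knot?

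A related problem is to determine the group of rationally slice knots. Cha [C07] found a subgroup $(\mathbb Z/2)^\infty$, which is detected algebraically and so exists in both the smooth and topological categories. Hom, Kang, Park and Stoffregen [HKPS] found a subgroup $\mathbb Z^\infty$ in the smooth category; see also [DKMPS]. Their Floer-theoretic proofs do not apply to locally flat discs. I know of no earlier proof that a rationally slice knot can have infinite topological order.

### New results

For a topological rational homology ball $Z$ with boundary $S^3$, put $d(Z)=\dim H_1(Z;\mathbb F_2)$.

**Theorem A.** *For every $n\ge1$ there is a negative amphichiral knot $K_n$, smoothly slice in $\natural^nV$, with the following property. If $K_n$ bounds a locally flat disc in a rational homology ball $Z$, then $d(Z)\ge n$.*

**Corollary B.** *We have $\operatorname{Kaw}(K_n)=n$. For $n\geq 2$, the knot $K_n$ has concordance order two and is not topologically concordant to any strongly negative amphichiral knot. In either category, the group of negative amphichiral concordance classes modulo the strongly negative amphichiral classes is isomorphic to $(\mathbb Z/2)^\infty$.*

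*Proof.* The first two statements follow from Theorem A, the results of Kawauchi and Levine, and $d(\natural^mV)=m$. Strongly negative amphichiral classes form a subgroup, by connected sum at fixed points. If $K_n$ and $K_m$ lie in the same coset, then $K_n$ is slice in $\natural^{m+1}V$, so $n\le m+1$. The quotient is therefore countably infinite, and it has exponent two. ∎

**Theorem C.** *There are knots $G_1,G_2,\dots$, each smoothly slice in $V$, such that no nontrivial integer linear combination of them bounds a locally flat disc in a rational homology ball $Z$ with $d(Z)=0$. In particular, the kernel of the map from the topological concordance group to the topological rational concordance group contains $\mathbb Z^\infty$.*

Thus Gordon's question has a negative answer if "negative amphichiral" is replaced by "strongly negative amphichiral". We do not settle the original question.

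### Method

Our method resembles an idea from Di Prisa's work on strongly invertible knots [DP]. A pair of real roots $\tau,\tau^{-1}$ of the Alexander polynomial is invisible to classical signatures, but yields an obstruction once a symmetry is required to exchange the two eigenspaces.

Our discs have no symmetry, so we force the exchange to happen inside the fundamental group. We tie in positive amphichiral companions whose symmetry exchanges the eigenspaces for $2$ and $1/2$. Signatures then force their meridians to be conjugate to their inverses in a solvable quotient of the disc group (Lemma 7.2). A jump at the real root rules this out unless certain longitudes die (Lemmas 3.1 and 5.2). Each of these longitudes is the exterior product of the eigenvectors for another pair of real roots, and at most $d(Z)$ of them can die independently (Proposition 4.1).

The technical tools are the $L^2$-signatures and higher-order linking forms of [COT, CT, Lei, CHL09]. Lemma 7.2 draws on work on knot reversal [Liv, Kim] and on the coprimality arguments of [CHL11]. Proposition 4.1 uses Stallings' relation between $H_2$ and nilpotent quotients [St].

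## 2. Preliminaries

Write $E(K)$, $M(K)$ and $A(K)$ for the exterior, the zero-surgery and the rational Alexander module of $K$. Write $K^*$ for the mirror image, with the string orientation carried along, and $-K$ for its reverse. A knot is *positive amphichiral* if $K^*=K$. Every nilpotent quotient of a knot group is cyclic, generated by a meridian.

### Two families of knots

For $k\ge1$, let $F_k$ be the two-bridge knot with fraction $(4k^2+1)/2k$. It has Seifert matrix $\left(\begin{smallmatrix}k&1\\0&-k\end{smallmatrix}\right)$. It is hyperbolic, invertible and amphichiral, hence strongly negative amphichiral and slice in $V$. Its Alexander polynomial is
$$\Delta_k=k^2(t-1)^2-t .$$
These polynomials are irreducible and pairwise coprime. The roots of $\Delta_k$ are $\alpha_k^{\pm2}$, where $\alpha_k=(1+\sqrt{4k^2+1})/2k$ is a positive quadratic irrational of norm $-1$.

For $q\ge1$, let $D_q$ be a knot with Seifert matrix $\left(\begin{smallmatrix}0&q+1\\q&0\end{smallmatrix}\right)$, and put $\tau=\tau_q=(q+1)/q$. Then $A(D_q)$ has a basis $x,y$ with $tx=\tau x$ and $ty=\tau^{-1}y$. After scaling, $x$ and $y$ are represented by elements of the commutator subgroup, which we also call $x$ and $y$. The Blanchfield pairing is nonsingular and vanishes on $(x,x)$, so
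$$\operatorname{Bl}(x,y)=\kappa/(t-\tau)\quad\text{for some }\kappa\in\mathbb Q^\times. \tag{1}$$

### Infection

Let $\{\gamma_i\}$ be an unlink disjoint from a knot $R$. *Infection* by knots $L_i$ replaces a tubular neighbourhood of $\gamma_i$ by $E(L_i)$, respecting orientations. The meridian of $L_i$ is glued to the zero-framed longitude of $\gamma_i$, and the longitude of $L_i$ to a meridian of $\gamma_i$. The result is a knot $K$ in $S^3$. In $M(K)$ we write $\gamma_i$ for the meridian of $L_i$.

There is a degree-one *collapse* $M(K)\to M(R)$, which maps each $E(L_i)$ to a solid torus. A homomorphism $\pi_1M(K)\to\Gamma$ with abelian image on every $\pi_1E(L_i)$ factors through the collapse. If these images are trivial, the collapse is a $\mathbb Q\Gamma$-homology equivalence, by Mayer–Vietoris. In particular, infection along null-homologous curves preserves the Alexander module and the Blanchfield pairing.

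### Disc exteriors

Suppose that $K$ bounds a locally flat disc in a rational homology ball $Z$. The disc has a normal bundle [FQ, §9.3]. Let $W$ be its exterior, and put $M=\partial W=M(K)$ and $\pi=\pi_1W$. Up to homotopy, $Z$ is $W$ with a 2-cell attached along a meridian $\mu$. Hence
$$H_*(W,\mu;\mathbb Q)=0,\qquad \dim H_3(W;\mathbb F_2)=\dim H_3(Z;\mathbb F_2)=d(Z). \tag{2}$$
Let $\phi:\pi\to\mathbb Z$ be the epimorphism with $c:=\phi(\mu)>0$.

A group $\Gamma$ is *PTFA* if it has a finite normal series with torsion-free abelian quotients. Such a group is torsion-free, its subgroups are PTFA, and $\mathbb Q\Gamma$ is an Ore domain [COT, §2]. Let $\mathcal K$ be its skew field of fractions.

Call an epimorphism $\psi:\pi\to\Gamma$ *admissible* if $\Gamma$ is PTFA and $\phi$ factors through $\psi$. The group $H=H_1(W;\mathbb Q\Gamma)=H_1(\ker\psi;\mathbb Q)$ is a left $\mathbb Q\Gamma$-module under conjugation. For a submodule $H'\subset H$, put
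$$\Gamma[H']=\pi\big/\ker(\ker\psi\to H/H').$$
The kernel of $\Gamma[H']\to\Gamma$ embeds equivariantly in $H/H'$, so $\Gamma[H']$ is again an admissible quotient.

We use three known facts about the von Neumann $\rho$-invariant. Let $\rho_0(L)$ be the average of the Levine–Tristram signature of $L$ over the circle. It is additive, changes sign under mirroring, and has absolute value $4/3$ on a trefoil.

**(S1)** [COT, Proposition 2.10 and Theorem 4.2] If $\psi$ is admissible, then $H_*(W;\mathcal K)=0$, $H_*(M;\mathcal K)=0$ and $\rho(M,\psi)=0$.

**(S2)** [CHL09, Lemma 2.3] Let $K$ be obtained from $R$ by infection. Let $\psi$ map $\pi_1M(K)$ to a PTFA group, with abelian image on each $\pi_1E(L_i)$, and let $\psi'$ be the induced map on $\pi_1M(R)$. Then
$$\rho(M(K),\psi)=\rho(M(R),\psi')+\sum_i\varepsilon_i\rho_0(L_i),$$
where $\varepsilon_i=0$ if $\psi(\gamma_i)=1$ and $\varepsilon_i=1$ otherwise.

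**(S3)** [C16, Theorem 1.9] For every knot $R$ and every homomorphism $\psi'$ from $\pi_1M(R)$, we have $|\rho(M(R),\psi')|\le C_0\operatorname{cr}(R)$. Here $\operatorname{cr}$ is the crossing number and $C_0=69713280$.

### Linking forms

Let $Y$ be a closed oriented 3-manifold with a map from $\pi_1Y$ to a PTFA group $\Gamma$, such that $H_*(Y;\mathcal K)=0$. Given 1-cycles $z,z'$ in the $\Gamma$-cover, choose $0\neq a\in\mathbb Q\Gamma$ and a 2-chain $C$ with $\partial C=az$. The higher-order linking form [COT, Lei] on $H_1(Y;\mathbb Q\Gamma)$ is
$$\operatorname{Bl}(z,z')=a^{-1}\sum_{g\in\Gamma}\langle C,gz'\rangle\, g\ \in\ \mathcal K/\mathbb Q\Gamma .$$
It has the following standard properties.

**(B1)** $\operatorname{Bl}(az,bz')=a\operatorname{Bl}(z,z')\bar b$, where $\bar g=g^{-1}$.

**(B2)** If $Y=M$, the quotient $\Gamma$ is admissible, and $z,z'$ die in $H_1(W;\mathbb Q\Gamma)$, then $\operatorname{Bl}(z,z')=0$.

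Indeed, let $z,z'$ bound chains $D,D'$ in the cover of $W$. The cycle $C-aD$ is torsion in homology by (S1), so its equivariant intersection with $D'$ vanishes. Thus $\operatorname{Bl}(z,z')$ is represented by $\pm D\cdot D'\in\mathbb Q\Gamma$.

**(B3)** A degree-one $\mathbb Q\Gamma$-homology equivalence preserves $\operatorname{Bl}$. This holds because the form is a composite of an inverse Bockstein, Poincaré duality and evaluation.

**(B4)** Let $E(J)\subset Y$ be a knot exterior whose group has infinite cyclic image in $\Gamma$. A component of its preimage is an infinite cyclic cover, with stabiliser generated by the image $g$ of a meridian. This gives a map $A(J)\to H_1(Y;\mathbb Q\Gamma)$ that intertwines $t$ with $g$. On its image, $\operatorname{Bl}$ is the classical pairing evaluated at $t=g$, with the sign reversed if the embedding reverses orientation. Two disjoint such exteriors generate orthogonal submodules. Both assertions follow by choosing $C$ inside the component.

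## 3. The jump at a real root

**Lemma 3.1.** *Let $\Gamma$ be PTFA and let $\phi:\Gamma\to\mathbb Z$ be onto. Suppose that $\phi(\mu)=c>0$, that $1\neq\ell\in\ker\phi$, and that $\tau>1$ is rational. Put $b=(\mu-\tau)^{-1}(1-\ell)\in\mathcal K$.*

1. *For all $g,h\in\Gamma$, we have $(1+g)\,b\,(1+h)\notin\mathbb Q\Gamma$.*
2. *Suppose that all roots of $f\in\mathbb Q[t]$ are simple, real and positive, and that $f(\tau)\ne0$. Then, modulo $\mathbb Q\Gamma$, the element $b$ is not a finite sum of elements $a f(\mu)^{-1}a'$ with $a,a'\in\mathbb Q\Gamma$.*

*Proof.* Choose $\sigma\in\Gamma$ with $\phi(\sigma)=1$, and let $\mathcal K_0$ be the skew field of fractions of $\mathbb Q[\ker\phi]$. The ring $\mathbb Q\Gamma$, and hence $\mathcal K$, embeds in both skew Laurent series fields $\mathcal K_0((\sigma^{-1}))$ and $\mathcal K_0((\sigma))$. Subtracting the second expansion from the first gives a map of $\mathbb Q\Gamma$-bimodules
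$$\mathcal J:\mathcal K/\mathbb Q\Gamma\longrightarrow\prod_{i\in\mathbb Z}\mathcal K_0\,\sigma^i .$$
For $\lambda>0$, put $\delta_\lambda=\sum_{i\in\mathbb Z}\lambda^{-i}\mu^i$. The two geometric series give $\mathcal J((\mu-\tau)^{-1})=\tau^{-1}\delta_\tau$. By partial fractions, $\mathcal J(f(\mu)^{-1})$ is a real linear combination of the $\delta_\lambda$ with $f(\lambda)=0$.

(1) Let $\mathcal F$ be the set of formal sums $F=\sum_{p\in\Gamma}F(p)\,p$ with rational coefficients such that

* the support of $F$ meets each fibre of $\phi$ in a finite set, and
* the function $p\mapsto\tau^{\phi(p)/c}F(p)$ is bounded.

This is a sub-bimodule of the target of $\mathcal J$, and it contains $\delta_\tau$.

Suppose that $0\ne F\in\mathcal F$ and $gF=\pm F$. Choose $p$ with $F(p)\neq0$. Then $|F(g^ip)|=|F(p)|$ for all $i\in\mathbb Z$. Boundedness forces $\phi(g)=0$. The finiteness condition then forces $g$ to have finite order, so $g=1$. The same argument applies on the right.

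Consequently, multiplication on either side by any $1+g$, or by $1-\ell$, is injective on $\mathcal F$. Hence $(1+g)\delta_\tau(1-\ell)(1+h)\neq0$, which proves (1).

(2) The coefficient of $\mu^i$ in $\delta_\tau(1-\ell)$ is $\tau^{-i}$. Its coefficient in $g\delta_\lambda h$ is either $0$ or $\lambda^{\phi(gh)/c}\lambda^{-i}$. If (2) failed, applying $\mathcal J$ would therefore give
$$\tau^{-i}=\sum_{f(\lambda)=0}a_\lambda(i)\lambda^{-i}\qquad(i\in\mathbb Z),$$
where each function $a_\lambda$ takes finitely many values. All the $a_\lambda$ are constant on some infinite set of integers. But a nontrivial real combination of exponentials with distinct positive bases has only finitely many integer zeros. This is a contradiction. ∎

## 4. Longitudes survive in a Heisenberg quotient

Keep the notation $K,Z,W,M,\pi,\phi,c$ of Section 2.

**Proposition 4.1.** *For every finite set $S$ of positive integers there is an admissible quotient $\psi_0:\pi\to\Gamma_0$ with the following properties.*

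* **(a)** *The group $\psi_0(\ker\phi)$ is nilpotent.*
* **(b)** *Let $J$ be a knot with $\Delta_J$ prime to $\Delta_k$ for all $k\in S$. Every homomorphism $\pi_1E(J)\to\Gamma_0$ that sends a meridian into $\phi^{-1}(c)$ has cyclic image.*
* **(c)** *Suppose that $|S|>d(Z)$. For each $k\in S$, choose any embedded copy of $E(F_k)$ in $M$ whose meridian is homologous to $\mu$. Then the longitude of at least one of these copies has nontrivial image in $\Gamma_0$.*

*Proof.* **Step 1: the quotient.** Put $N=\ker\phi$ and $\Lambda=\mathbb Q[s^{\pm1}]$, where $s$ generates the deck group of the infinite cyclic cover. By (S1), the modules $H_i(W;\Lambda)$ are finitely generated and torsion.

Write $c=2^ec'$ with $c'$ odd. Let $\Phi$ be the cyclotomic polynomial of order $2^e$, so that $\Phi=s-1$ if $e=0$. A subscript $\Phi$ denotes the $\Phi$-primary part of a module or of an element.

Let $U_k\subset H_1(N;\mathbb Q)$ be the summand annihilated by a power of $\Delta_k(s^c)$. Put $U=\bigoplus_{k\in S}U_k$, and let $u:N\to U$ be the projection. Let $s$ act diagonally on $\wedge^2U$, the exterior square over $\mathbb Q$. Evaluating the cocycle $(g,h)\mapsto u(g)\wedge u(h)$ gives a $\Lambda$-linear map
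$$H_2(N;\mathbb Q)\to\wedge^2U .$$
Call its image $I$.

Embed $(\wedge^2U/I)_\Phi$ in a finite direct sum $T$ of copies of $\Lambda[\Phi^{-1}]/\Lambda$. The module $T$ is divisible, hence injective. Let $\beta:\wedge^2U\to T$ be the resulting map. Then $\beta(w)=0$ if and only if $w_\Phi\in I$.

Let $g\in\pi$ act on $U$ and $T$ as $s^{\phi(g)}$. Choose $\sigma\in\pi$ with $\phi(\sigma)=1$, and extend $u$ to a crossed homomorphism on $\pi$ by $u(g\sigma^i)=u(g)$ for $g\in N$. Then $\beta(u(g)\wedge g\,u(h))$ is a 2-cocycle on $\pi$.

Since $T$ is injective, restriction and evaluation give an isomorphism
$$H^2(\pi;T)\cong\operatorname{Hom}_\Lambda(H_2(N;\mathbb Q),T).$$
Our cocycle maps to zero because $\beta(I)=0$. So there is a function $v:\pi\to T$ with
$$v(gh)=v(g)+g\,v(h)+\beta(u(g)\wedge g\,u(h)).$$

Let $\mathcal H=T\times U$ be the Heisenberg group with product
$$(v,u)(v',u')=(v+v'+\beta(u\wedge u'),\ u+u').$$
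Then $(v,u,\phi)$ is a homomorphism from $\pi$ to $\mathcal H\rtimes\langle s\rangle$. This group is PTFA, with successive quotients $T$, $U$ and $\mathbb Z$. Let $\Gamma_0$ be the image of $\pi$. Property (a) is immediate.

**Step 2: proof of (b).** The commutator subgroup of $\pi_1E(J)$ maps into $\mathcal H$. Its projection to $U$ factors through $A(J)$, with $t$ acting as $s^c$. This projection is zero, since $\Delta_J(s^c)$ acts injectively on $U$.

The commutator subgroup therefore maps into $T$, again through $A(J)$ with $t$ acting as $s^c$. Since $\Delta_J(s^c)\equiv\Delta_J(1)\neq0 \pmod\Phi$, this map is also zero.

**Step 3: the class of a longitude.** Fix $k\in S$ and a copy of $E(F_k)$. The module $A(F_k)\cong\mathbb Q[t^{\pm1}]/\Delta_k$ maps to $U_k$, with $t$ acting as $s^c$. Let $z\in U_k$ be the image of a generator, and put $w_k=z\wedge s^cz$.

The longitude of $F_k$ is a commutator $[a,b]$ of generators of the group of a genus one Seifert surface. The Seifert matrix is nonsingular, so $a,b$ give a rational basis of $A(F_k)$. The longitude thus maps to $2\beta(u(a)\wedge u(b))\in T$, which is a nonzero rational multiple of $\beta(w_k)$. Hence
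$$\text{the longitude dies in }\Gamma_0\iff (w_k)_\Phi\in I. \tag{3}$$

We claim that $(w_k)_\Phi\ne0$. Let $p(s)$ generate the annihilator of $z$. It divides the squarefree polynomial $\Delta_k(s^c)$. The generator of $A(F_k)$ has self-pairing $h(t)/\Delta_k(t)$ with $h$ prime to $\Delta_k$. Applying (B1), (B2) and (B4) with $\Gamma=\mathbb Z$ gives
$$\Delta_k(s^c)\mid p(s)p(s^{-1}).$$
So $p$ has a positive real root $\theta=\alpha^{2/c}$, where $\alpha$ is $\alpha_k$ or $\alpha_k^{-1}$. Put $\omega=\alpha^2=\theta^c$ and $\theta_0=\theta^{2^e}$.

The polynomial $X^{c'}-\omega$ has an irreducible factor of odd degree over the real field $\mathbb Q(\omega)=\mathbb Q(\alpha)$. This factor has a real root, which must be $\theta_0$. Its conjugate under $\omega\mapsto\omega^{-1}$ also has a real root, which must be $\theta_0^{-1}$. Therefore some automorphism $\iota$ of $\overline{\mathbb Q}$ sends $\theta_0$ to $\theta_0^{-1}$.

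Put $\theta'=\iota(\theta)$. This is a root of $p$, with $(\theta')^c=\omega^{-1}$ and $(\theta\theta')^{2^e}=1$. If $e\ge1$, then also
$$(\theta\theta')^{c/2}=\alpha\,\iota(\alpha)=-1.$$
In all cases $\theta\theta'$ is a root of $\Phi$.

The space $\mathbb C\otimes\Lambda z$ has a basis of $s$-eigenvectors $z_\vartheta$, indexed by the roots of $p$, with $z=\sum z_\vartheta$. The coefficient of $z_\theta\wedge z_{\theta'}$ in $w_k$ is $\omega^{-1}-\omega\neq0$. This basis vector has eigenvalue $\theta\theta'$, which proves the claim.

Since $t$ has determinant one on $A(F_k)$, we have $s^cw_k=w_k$. As $s^c-1$ is squarefree, $(w_k)_\Phi$ generates a copy of $\Lambda/\Phi$. These elements lie in the distinct summands $\wedge^2U_k$, so together they generate $(\Lambda/\Phi)^{|S|}$.

**Step 4: counting relations.** Let $j$ be the number of cyclic summands of $H_2(W;\Lambda)_\Phi$. Write $\Lambda/\Phi=\mathbb Q(\zeta)$. The universal coefficient theorem gives
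$$j=\dim_{\mathbb Q(\zeta)}\operatorname{Tor}_1^\Lambda(H_2(W;\Lambda),\mathbb Q(\zeta))\le\dim_{\mathbb Q(\zeta)}H_3(W;\mathbb Q(\zeta)).$$
Since $\zeta$ has 2-power order, there is a ring map $\mathbb Z[\zeta]\to\mathbb F_2$ with $\zeta\mapsto1$. It reduces the twisted chain complex of a finite CW model of $W$ to the untwisted complex with $\mathbb F_2$ coefficients. Ranks of matrices cannot increase under reduction. By (2),
$$j\le\dim H_3(W;\mathbb F_2)=d(Z).$$

Now $H_2(W;\Lambda)$ surjects onto $H_2(N;\mathbb Q)$, and hence onto $I$. So $I_\Phi$ is generated by at most $d(Z)$ elements. As $\Lambda$ is a principal ideal domain, the same holds for its submodules. If all the longitudes die, then (3) and Step 3 give $(\Lambda/\Phi)^{|S|}\subset I_\Phi$, so $|S|\le d(Z)$. This proves (c). ∎

## 5. The construction

Fix $q,n\geq 1$. Write $S^3=B_+\cup(S^2\times[-1,1])\cup B_-$, and let $r$ be the reflection in $S^2\times0$. Let $R=D_q\#-D_q$ consist of a knotted arc of type $D_q$ in $B_+$, its reflection, and the two vertical segments over the poles of $S^2$. Then
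$$E(R)=E_+\cup(S^1\times\Pi)\cup E_-,\qquad \Pi=[0,n+1]\times[-1,1],$$
where $E_+\cong E(D_q)$ and $E_-=r(E_+)$.

Take the base point $*=(1,(0,1))\in E_+$, and let $\mu$ be the circle factor through it. For $1\le j\le n$, put $m_j=S^1\times(j,0)$. These are meridians of $R$ lying in the mirror sphere.

For $0\le j\le n$, let $v_j$ be the following path in $1\times\Pi$ from $*$ to $r(*)$. It runs along the top edge to $(j+\frac12,1)$, straight down, and back along the bottom edge. The loop $v_{j-1}v_j^{-1}$ is a meridian of $m_j$.

For each $1\leq j\leq n$, choose a short arc in the circle $S^1\times(j-\frac12,1)$ and another in $S^1\times(j+\frac12,1)$. Choose all $2n$ arcs to be disjoint and near $1\in S^1$. Push their interiors into $E_+$, obtaining a trivial tangle in $B_+$. Each strand determines an element of $\pi_1(E_+,*)$: close it by its short arc and join it to $*$ along the top edge.

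Pushing a finger of a strand across the knotted arc multiplies this element by any chosen conjugate of $\mu^{\pm1}$. If the knotted arc is ignored, this move is an isotopy of the tangle rel boundary. By such moves, arrange that the two strands belonging to $j$ represent $x$ and $y$, respectively.

Join each strand to its reflection by two vertical segments. This gives closed curves $\xi_j$ and $\eta_j$. In the exterior of $R\cup m_1\cup\dots\cup m_n$ there are free homotopies
$$\xi_j\simeq x\cdot v_{j-1}\,r(x)^{-1}v_{j-1}^{-1},\qquad \eta_j\simeq y\cdot v_j\,r(y)^{-1}v_j^{-1}. \tag{4}$$
In particular, these curves have linking number zero with $R$. The $3n$ curves $m_j,\xi_j,\eta_j$ form an unlink, as one sees by ignoring $R$ and retracting the fingers.

Given positive integers $k_1,\dots,k_n$ and knots $P_1,\dots,P_{2n}$, define
$$K(q;k_1,\dots,k_n;P_1,\dots,P_{2n}) \tag{5}$$
by infecting $R$ along $m_j$ by $F_{k_j}$, along $\xi_j$ by $P_{2j-1}$, and along $\eta_j$ by $P_{2j}$. If all the $P_i$ are trivial, this knot is $D_q\#F_{k_1}\#\cdots\#F_{k_n}\#-D_q$.

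**Lemma 5.1.** *The knot (5) is smoothly slice in $\natural^nV$. If every $P_i$ is positive amphichiral, then it is negative amphichiral.*

*Proof.* Let $\mathcal U$ be the unlink formed by the $\xi_j$ and $\eta_j$. The link $R\cup\mathcal U$ is the double of a tangle in upper half-space, consisting of the knotted arc and a trivial tangle. After an isotopy, each strand of the trivial tangle has just one critical point for the height function, a maximum. Pull these maxima up along generic vertical rays until they lie above the whole knotted arc.

For $h\ge0$, consider the double of the part of the tangle above height $h$. Let $h$ increase until it just passes the top of the knotted arc. The components of $\mathcal U$ move by an isotopy. The remaining components sweep out the usual ribbon disc for $D_q\#-D_q$, disjoint from $\mathcal U$. Undoing the isotopy, we see that $R$ bounds a smooth disc in $E(\mathcal U)\times[0,1]$. Hence any infection of $R$ along $\mathcal U$ is slice in $B^4$.

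The knot (5) is obtained from such a slice knot by $n$ further infections, with companions $F_{k_j}$. Each $F_{k_j}$ is concordant to the unknot in a punctured $V$. The zero-framings at the two ends agree because $V$ is a rational homology ball. Insert the product of the pattern with an interval into a tubular neighbourhood of this annulus. This gives a concordance in a punctured $V$ between the knots before and after the infection. Stacking these concordances proves the first claim.

The reflection $r$ reverses $R$, preserves the orientation of each $m_j$, and reverses each $\xi_j$ and $\eta_j$. On $\partial E(F_{k_j})$ it therefore preserves the meridian and reverses the longitude. On $\partial E(P_i)$ it reverses the meridian and preserves the longitude. Up to isotopy, these are the boundary maps of a negative and a positive amphichiral symmetry, respectively. So $r$ extends over all the inserted exteriors. ∎

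In the language of [DLS], the amphichiral examples mix coherent and incoherent companions. The next lemma describes how the two kinds interact.

**Lemma 5.2.** *Suppose that $K$ bounds a locally flat disc in $Z$ and has the knot (5) as a connected summand, possibly the only one. Let $\Gamma_0$ be given by Proposition 4.1, for any $S$. Then every $\pi_1E(P_i)$ dies in $\Gamma_0$. For each $j$, suitable lifts $\xi_j,\eta_j\in H_1(M;\mathbb Q\Gamma_0)$ satisfy*
$$\operatorname{Bl}(\xi_j,\eta_j)=\kappa\,(\mu-\tau_q)^{-1}(1-\ell_j), \tag{6}$$
*where $\ell_j\in\Gamma_0$ is the image of a suitably based and oriented longitude of $F_{k_j}$.*

*If the exterior of another summand $K'$ has cyclic image in $\Gamma_0$, then $\xi_j$ and $\eta_j$ are orthogonal to the submodule generated by $A(K')$.*

*Proof.* The group $\pi_1E(P_i)$ maps into $\ker\phi$. By Proposition 4.1(a), its image in $\Gamma_0$ is nilpotent, hence cyclic. So the coefficient system factors through the manifold $M'$ obtained by collapsing all the $E(P_i)$.

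The manifold $M'$ contains $E_+$ and $E_-$. Their Alexander polynomials have rational roots and so are prime to every $\Delta_k$. By Proposition 4.1(b), their groups have cyclic image. Thus $x,y,r(x),r(y)$ die in $\Gamma_0$. By (4), so do all the $\xi_j$ and $\eta_j$, and hence all the groups $\pi_1E(P_i)$. By (B3), we may compute in $M'$.

Fix a lift of $*$. Let $\tilde E_+$ be the component over $E_+$ that contains it. Let $\tilde E_-$ be the component over $E_-$ reached by lifting $v_{j-1}$. Both have stabiliser $\langle\mu\rangle$, since $v_{j-1}r(\mu)v_{j-1}^{-1}=\mu$. Let $X_+,Y_+$ be the classes of $x,y$ in $\tilde E_+$, and let $X_-,Y_-$ be those of $r(x),r(y)$ in $\tilde E_-$.

Let $\ell_j$ be the image of $v_{j-1}v_j^{-1}$. This loop is a meridian of $m_j$, hence a longitude of $F_{k_j}$. By (4),
$$\xi_j=X_+-X_-,\qquad \eta_j=Y_+-\ell_j^{-1}Y_- .$$
The map $r:E_+\to E_-$ reverses orientation and preserves the meridian. So (1) and (B4) give $\operatorname{Bl}(X_\pm,Y_\pm)=\pm\kappa(\mu-\tau_q)^{-1}$, and the mixed pairings vanish. Formula (6) now follows from (B1).

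The last statement follows from (B4), since $E(K')$ is disjoint from $E_\pm$. ∎

## 6. Proof of Theorem C

Put $R_k=D_k\#F_k\#-D_k$. Let $L_k$ be a connected sum of enough right-handed trefoils that
$$|\rho_0(L_k)|>C_0\operatorname{cr}(R_k).$$
Using $n=1$ in (5), define $G_k=K(k;k;L_k,L_k)$. By Lemma 5.1, it is smoothly slice in $V$.

Suppose that a nontrivial linear combination $K$ bounds a locally flat disc in $Z$, with $d(Z)=0$. After replacing $K$ by $-K$ if necessary, write $K=aG_k\#K'$, where $a>0$ and $K'$ is a combination of the $G_i$ with $i\ne k$.

The module $A(K')$ is a direct sum of copies of $A(D_i)$ and $A(F_i)$ with $i\neq k$. It is therefore annihilated by a polynomial $f$ with simple positive roots and $f(\tau_k)\ne0$. Also $\Delta_{K'}$ is prime to $\Delta_k$. It has no roots on the unit circle, so $\rho_0(K')=0$.

Apply Proposition 4.1 with $S=\{k\}$. By (b), the group of $E(K')$ has cyclic image in $\Gamma_0$. Since $|S|>d(Z)$, part (c) applies separately to each of the $a$ copies of $E(F_k)$. All their longitudes therefore survive.

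Let $H'\subset H_1(W;\mathbb Q\Gamma_0)$ be the submodule generated by $A(K')$, and put $\Gamma_1=\Gamma_0[H']$. We claim that in each copy of $G_k$, at least one of $\xi_1,\eta_1$ survives in $\Gamma_1$.

Suppose that both die. Then there are $z,z'\in H_1(M;\mathbb Q\Gamma_0)$, in the submodule generated by $A(K')$, such that $\xi_1-z$ and $\eta_1-z'$ die in $W$. By (B2) and Lemma 5.2,
$$\kappa(\mu-\tau_k)^{-1}(1-\ell_1)+\operatorname{Bl}(z,z')=0.$$
The meridian of $K'$ is conjugate to $\mu$. So by (B1) and (B4), $\operatorname{Bl}(z,z')$ is a sum of elements of $\mathbb Q\Gamma_0\, f(\mu)^{-1}\,\mathbb Q\Gamma_0$. Since $\ell_1\ne1$, this contradicts Lemma 3.1(2), and the claim follows.

The knot $K$ is obtained from $aR_k$ by $2a$ infections by $L_k$ and one infection by $K'$ along a meridian. Each $\pi_1E(L_k)$ dies in $\Gamma_0$, so it has abelian image in $\Gamma_1$. The group $\pi_1E(K')$ has abelian image in $\Gamma_1$ by the choice of $H'$. Hence (S1) and (S2) give
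$$0=\rho(M(aR_k),\psi')+b\,\rho_0(L_k)$$
for some homomorphism $\psi'$ and some integer $b\ge a$. But (S3) gives
$$|\rho(M(aR_k),\psi')|\le aC_0\operatorname{cr}(R_k)<a|\rho_0(L_k)|.$$
This contradiction proves Theorem C. ∎

## 7. Proof of Theorem A

### The knots

Put $D=D_1$, so that $\tau=2$. Represent $x$ and $y$ by curves in $E(D)$ that form a two-component unlink in $S^3$. This can be arranged by crossing changes among the curves.

For $1\le k\le4n$, let $L_k$ now denote the connected sum of $2^k\nu$ right-handed trefoils, with $\nu$ to be chosen below. For $1\le i\le 2n$, let $Q_i$ be obtained from $D$ by infecting along $x$ by $L_{2i-1}$ and along $y$ by $L_{2i}$. Put
$$P_i=Q_i\#Q_i^*,\qquad K_n=K(1;1,2,\dots,n;P_1,\dots,P_{2n}).$$
Each $P_i$ is positive amphichiral. By Lemma 5.1, $K_n$ is negative amphichiral and smoothly slice in $\natural^nV$.

Let $K^0$ be the knot obtained by using unknots in place of all the $L_k$. It does not depend on $\nu$. Choose $\nu$ so that
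$$\tfrac43\nu>C_0\operatorname{cr}(K^0).$$
The knot $K_n$ is obtained from $K^0$ by infection along an unlink of $8n$ curves $\gamma_k,\gamma_k^*$, with companions $L_k,L_k^*$. Here $\gamma_{2i-1}$ and $\gamma_{2i}$ are the curves $x$ and $y$ of $Q_i$, and the starred curves are their mirror images.

Suppose that $K_n$ bounds a locally flat disc in a rational homology ball $Z$.

**Lemma 7.1.** *Suppose that an admissible quotient has abelian image on every $\pi_1E(L_k)$ and $\pi_1E(L_k^*)$. Then for each $k$, the curve $\gamma_k$ dies in that quotient if and only if $\gamma_k^*$ does.*

*Proof.* Let $\varepsilon_k,\varepsilon_k^*\in\{0,1\}$ record whether the two curves survive. By (S1)–(S3),
$$\tfrac43\nu\,\Big|\sum_k(\varepsilon_k-\varepsilon_k^*)2^k\Big|\le C_0\operatorname{cr}(K^0).$$
The sum is an integer, so it is zero by the choice of $\nu$. Uniqueness of binary expansions gives $\varepsilon_k=\varepsilon_k^*$. ∎

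### Forcing an inversion

Take $\Gamma_0$ from Proposition 4.1 with $S=\{1,\dots,n\}$. Put $\Gamma_1=\Gamma_0[0]$ and $B=\ker(\Gamma_1\to\Gamma_0)$. The group $B$ is torsion-free abelian and embeds equivariantly in $H_1(W;\mathbb Q\Gamma_0)$.

By Lemma 5.2, each $\pi_1E(P_i)$ maps into $B$, so its commutator subgroup dies in $\Gamma_1$. In particular, all the groups $\pi_1E(L_k)$ and $\pi_1E(L_k^*)$ die in $\Gamma_1$. Lemma 7.1 therefore applies to $\Gamma_1[H']$ for every submodule $H'$ of $H:=H_1(W;\mathbb Q\Gamma_1)$.

**Lemma 7.2.** *The image $g\in B$ of a meridian of $P_i$ is conjugate to $g^{-1}$ in $\Gamma_1$.*

*Proof.* We may assume that $g\ne1$. Then (B4) gives a map
$$A(P_i)=A(D)\oplus A(D^*)\longrightarrow H_1(M;\mathbb Q\Gamma_1),$$
with $t$ acting as $g$. Write $x,y,x^*,y^*$ for the images of the four basis elements. Mirroring reverses the meridian, so it exchanges the eigenvalues $2$ and $1/2$. Thus
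$$(2g-1)x^*=0,\qquad (2g^{-1}-1)y^*=0,\qquad \operatorname{Bl}(x,y)=\kappa(g-2)^{-1}.$$

Apply Lemma 7.1 to $\Gamma_1[H']$, where $H'$ is generated by the image of $x^*$ in $H$. The curve $\gamma_{2i-1}^*$ dies there, so $\gamma_{2i-1}$ does too. Hence, in $H$, the class $x$ is a finite rational combination of translates $hx^*$ with $h\in\Gamma_1$.

The translate $hx^*$ is annihilated by $2hgh^{-1}-1$. These annihilators lie in the commutative ring $\mathbb QB$. So $ax$ dies in $H$ for some finite product $a$ of elements $2g'-1$, with each $g'$ conjugate to $g$. The same argument with $y^*$ shows that $\bar b\,y$ dies in $H$ for another such product $b$.

By (B1) and (B2), we have $a(g-2)^{-1}b\in\mathbb Q\Gamma_1$. Thus $ab=(g-2)w$ for some $w\in\mathbb Q\Gamma_1$. Keeping only the terms supported on $B$ gives
$$g-2\ \text{ divides }\ \prod_l(2g_l-1)\ \text{ in }\mathbb QB, \tag{7}$$
for finitely many conjugates $g_l$ of $g$.

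Suppose that no $g_l$ equals $g^{-1}$. Since $B$ is torsion-free abelian, there is a homomorphism $\chi:B\to\mathbb Q$ with $\chi(g)=1$ and $\chi(gg_l)\neq0$ for all $l$. Consider the ring map $\mathbb QB\to\mathbb R$ given by $p\mapsto2^{\chi(p)}$ for $p\in B$. It kills $g-2$, and it sends $2g_l-1$ to $2^{\chi(gg_l)}-1\ne0$. This contradicts (7). ∎

### Conclusion

Fix $j$, and take the lifts $\xi_j,\eta_j$ of Lemma 5.2. Their images in $H_1(W;\mathbb Q\Gamma_0)$ lie in $B$ and are represented by meridians of $P_{2j-1}$ and $P_{2j}$. Conjugation on $B$ is the module action of $\Gamma_0$. So Lemma 7.2 provides $g,h\in\Gamma_0$ such that $(1+g)\xi_j$ and $(1+h)\eta_j$ die in $H_1(W;\mathbb Q\Gamma_0)$.

By (B1), (B2) and (6),
$$(1+g)(\mu-2)^{-1}(1-\ell_j)(1+h^{-1})\in\mathbb Q\Gamma_0 .$$
Lemma 3.1(1) forces $\ell_j=1$. Thus the longitudes of all of $F_1,\dots,F_n$ die in $\Gamma_0$. By Proposition 4.1(c), we conclude that $n\le d(Z)$. ∎
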